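\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\BL}{\mathrm{BL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Law}{\mathrm{Law}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\sB}{\mathsf B}

\begin{document}

\title[Stability of all Brascamp-Lieb inequalities]{Sharp Stability of All Brascamp-Lieb Inequalities, and an Inverse Theorem for Large Deficits}
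\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, the deficit of every Euclidean forward Brascamp-Lieb inequality with finite constant. It is comparable to a squared Hellinger distance to an explicit family of product models, built from a composition series of the datum. Neither extremizability nor Gaussian stability is assumed. For simple data we also characterize, with polynomial bounds, the functions that attain a fraction $1/K$ of the sharp constant: they correlate with the projections of a single $K^{O(1)}$-approximate group.
\end{abstract}

\maketitle

\section{Introduction}

A stability theorem turns near-equality in a sharp inequality into structural information. Such theorems are known with the best exponent for the Sobolev \cite{BE}, isoperimetric \cite{FMP} and Pr\'ekopa-Leindler \cite{FvHT} inequalities, among many others.

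This paper concerns the forward Brascamp-Lieb inequalities, which need not have optimizers. We describe the near-extremizers of all of them. For simple data, we also describe the functions that attain any given fraction of the optimal constant.

\subsection{Brascamp-Lieb inequalities}
A datum $(\mathbf C,p)$ consists of linear surjections $C_j:H\to H_j$, $1\le j\le m$, between Euclidean spaces of dimensions $n$ and $n_j$, and of exponents $p_j>0$. For a tuple $f=(f_j)$ of probability densities on the spaces $H_j$, set
\[
F(x)=\prod_{j=1}^m f_j(C_jx)^{p_j}.
\]
The constant $\BL=\BL(\mathbf C,p)$ is the supremum of $\int_HF$. By Lieb's theorem \cite{Lieb} it can be computed on Gaussians. We call the datum finite if $\BL<\infty$, and use the following facts from \cite{BCCT}.
\begin{itemize}
\item[(a)] The datum is finite if and only if $n=\sum_jp_jn_j$ and $\dim V\le\sum_jp_j\dim C_jV$ for all subspaces $V\subset H$. A subspace giving equality is \emph{critical}. A finite datum is \emph{simple} if only $0$ and $H$ are critical.
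\item[(b)] If $V$ is critical, the induced data $V\to C_jV$ and $H/V\to H_j/C_jV$ are finite, and $\BL$ is the product of their constants.
\item[(c)] After linear changes of variables, a simple datum is \emph{geometric}: the maps are orthogonal projections $P_j$ with $\sum_jp_jP_j=\id$. Geometric data have $\BL=1$.
\end{itemize}
In a geometric datum, a subspace invariant under all the $P_j$ is critical, as one sees by taking traces. By \cite{Val}, the normalized extremizers of a simple geometric datum of dimension at least two are the tuples of marginals of the Gaussians $\cN(b,\sigma^2\id)$.

\subsection{The stability question}
The deficit and the Hellinger distance are
\[
\delta(f)=1-\frac1{\BL}\int_HF,\qquad d(f,g)=\|\sqrt f-\sqrt g\|_{L^2}.
\]
Stability was first studied for special data, such as the inequalities of H\"older \cite{Aldaz}, Young \cite{ChristY} and Loomis-Whitney \cite{EFKY}. Bennett and Tao \cite{BT} asked which data have only nearly Gaussian near-extremizers, and Bennett and Christ \cite{BC} showed that this is the case when all $p_j\in(\frac12,1)$. Ammari then settled the case in which the constant is attained.

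\begin{theorem}[{\cite[Theorem 1.1 as numbered in \cite{AF}]{Amm}}]\label{thm:Amm}
If $(\mathbf C,p)$ has an extremizer, there is a constant $C$ such that every tuple $f$ of probability densities admits a normalized extremizer $g$ with $\sum_jd(f_j,g_j)^2\le C\delta(f)$.
\end{theorem}

Ammari and Figalli \cite{AF} answered the question of Bennett and Tao. Near-extremizers are nearly Gaussian exactly when no two nested critical subspaces have dimensions differing by one, and they are then within $C\sqrt\delta$ of a Gaussian tuple whose deficit is at most $C\delta$.

These results leave out the data that have neither extremizers nor Gaussian near-extremizers. For such data there is no given family to compare with. The linearized problem may also have no spectral gap: for $\|f*g\|_2\le\|f\|_1\|g\|_2$, any $f\ge0$ is admissible together with any $g\ge0$ that is almost invariant under the relevant translations. We begin by identifying the right family.

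Let $(\mathbf C,p)$ be finite, and fix a maximal chain $0=V_0\subsetneq\dots\subsetneq V_r=H$ of critical subspaces. Each $W_k=V_k/V_{k-1}$, with its maps onto $C_jV_k/C_jV_{k-1}$, is a simple datum. Give it an inner product that makes it geometric. The orthogonal sum
\[
W=W_1\oplus\dots\oplus W_r
\]
is a geometric datum, called the \emph{graded datum}. We denote its projections by $P_j$, set $Q_j=\id-P_j$, and call $k$ the \emph{level} of $W_k$.

If $W_k$ is a line, its \emph{type} is the set $A=\{j:P_jW_k\ne0\}$, which satisfies $\sum_{j\in A}p_j=1$. Let $W_A$ be the sum of the lines of type $A$. The other $W_k$ are called \emph{Gaussian}. The \emph{blocks} of $W$ are the spaces $W_A$ and the Gaussian $W_k$.

\begin{definition}
A \emph{splitting} is a linear isomorphism $D:W\to H$ such that each $D|_{W_k}$ is a section of $V_k\to W_k$. A \emph{model law} $\nu$ is a product over the blocks, of an arbitrary probability density on each $W_A$ and of a Gaussian $\cN(b_k,\sigma_k^2\id)$ on each Gaussian $W_k$. A \emph{model} is a pair $(D,\nu)$.

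A model law factors as $\nu=\nu_j\otimes\rho_j$ on $P_jW\oplus Q_jW$. For $z\in Q_jW$, we write $g_j^z$ for the density of $C_jD(u+z)$, where $u$ has law $\nu_j$.
\end{definition}

For a given model and index $j$, the densities $g_j^z$ are translates of one another. Our first main result is the following.

\begin{theorem}\label{thm:main}
Let $(\mathbf C,p)$ be any finite datum. There is a constant $C$, depending only on the graded datum, such that every tuple $f$ of probability densities satisfies
\[
C^{-1}\delta(f)\;\le\;\inf_{(D,\nu)}\ \sum_{j=1}^m\int d(f_j,g_j^z)^2\,d\rho_j(z)\;\le\;C\delta(f).
\]
\end{theorem}

Since the estimate is two-sided, it gives a necessary and sufficient condition for near-extremality, with the sharp exponent. The condition has two parts. Each $f_j$ must be close to an affine image of $\nu_j$. Moreover, the translations by which the datum differs from its graded version must move this image very little. Theorem~\ref{thm:Amm} enters the proof only for simple data.

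\begin{example}
Consider $\int f_1(x)^{2/3}f_2(y)^{2/3}f_3(x+y+t)^{2/3}f_4(t)\,dx\,dy\,dt$. Here $V_1=\{t=0\}$ carries Young's datum, and $W_2$ is a line of type $\{4\}$. This datum is covered by neither \cite{Amm} nor \cite{AF}. Theorem~\ref{thm:main} says that $\delta(f)$ is comparable to
\[
\inf_{\sigma,b_1,b_2,b_3}\bigg\{\sum_{j=1}^3d\big(f_j,\cN(b_j,\sigma^2)\big)^2+\int\min\Big\{1,\frac{(b_1+b_2+t-b_3)^2}{\sigma^2}\Big\}f_4(t)\,dt\bigg\}.
\]
\end{example}

The next corollary extends the estimate of \cite{AF} to all data. It also answers the question of Bennett and Tao for each function separately.

\begin{corollary}
Let $(\mathbf C,p)$ be finite. If $\delta(f)>0$, there are a model and a tuple $g=(g_j^{z_j})_j$ with
\[
\sum_jd(f_j,g_j)^2+\delta(g)\le C\delta(f).
\]
If the index $j$ belongs to no type, $f_j$ is therefore within $C\sqrt{\delta(f)}$ of a Gaussian. If $j$ belongs to a type, there is an extremizing sequence whose $j$-th component stays away from all Gaussians.
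\end{corollary}

\begin{proof}
Take a nearly optimal model, and choose each $z_j$ so that $d(f_j,g_j^{z_j})^2$ is at most its average. The triangle inequality and the left inequality of Theorem~\ref{thm:main} bound $\delta(g)$. If $j$ belongs to no type, then $\nu_j$ is Gaussian.

For the last claim, fix a model whose factors on the spaces $W_A$ are not Gaussian, and dilate each $W_k$ by $\lambda^{-k}$. In the notation of \eqref{eq:coord} below, this amounts to keeping $\nu$ and multiplying the part of $E_j$ that maps level $k$ to level $l<k$ by $\lambda^{l-k}$. Hence $\int d(g_j^0,g_j^z)^2d\rho_j\to0$ as $\lambda\to\infty$, and the tuples $(g_j^0)_j$ form an extremizing sequence. Each $g_j^0$ is a linear image of $\nu_j$, so its distance to the Gaussians does not depend on $\lambda$.
\end{proof}

The estimates above say nothing once $\delta(f)$ exceeds a small constant, and new examples do appear then. For Young's inequality, thin neighbourhoods of long arithmetic progressions attain a fixed fraction of the sharp constant, and they are almost orthogonal to all Gaussians. For that inequality the Balog-Szemer\'edi-Gowers theorem describes all such examples, and this is the starting point of \cite{ChristY,ChristHY}; see also \cite{ET}. A general datum has no visible convolution, and we know of no earlier result of this kind for general data. Our second main result shows that additive structure is nevertheless forced.

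A \emph{$K$-approximate group} is a non-empty, bounded, open, symmetric set $\Gamma\subset H$ such that $\Gamma+\Gamma$ is covered by at most $K$ translates of $\Gamma$.

\begin{theorem}\label{thm:inverse}
Let $(\mathbf C,p)$ be simple, with $n\ge2$. There is a constant $C$ with the following property. If $K\ge2$ and the probability densities $f_j$ satisfy $\int_HF\ge\BL/K$, then there are a $K^C$-approximate group $\Gamma$ and a point $x_0\in H$ such that
\begin{equation}\label{eq:inverse}
\prod_j|C_j\Gamma|^{p_j}\le K^C|\Gamma|,\qquad
\Big|\Big\{x\in x_0+\Gamma:\ f_j(C_jx)\ge\frac{K^{-C}}{|C_j\Gamma|}\ \text{ for all }j\Big\}\Big|\ge K^{-C}|\Gamma|.
\end{equation}
\end{theorem}

Conversely, \eqref{eq:inverse} gives $\int F\ge K^{-C'}$ at once, so the theorem is a characterization up to the value of the exponent. Some hypothesis on the datum is needed, since arbitrary functions occur in the extremizers of H\"older's inequality. We do not treat large deficits for non-simple data.

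\subsection{Structure of the paper}
In Section~\ref{sec:models} we restate Theorem~\ref{thm:main} in terms of a single random vector in $H$. Section~\ref{sec:gap} contains two substitutes for a spectral gap, which apply to functions with no regularity or integrability. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} by induction along the chain of critical subspaces. Section~\ref{sec:inverse} proves Theorem~\ref{thm:inverse}. There we find a copy of Young's configuration in the lattice generated by the kernels of the $C_j$, and carry its additive structure through the lattice up to $H$.

\medskip\noindent\textbf{Notation.} We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ if also $b\lesssim a$. In Sections~\ref{sec:models} to~\ref{sec:proof}, constants depend only on the graded datum. In particular, they never depend on a model. We identify measures with their densities, and write $\tau_v$ for translation by $v$ and $a\wedge b$ for $\min\{a,b\}$.

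\section{Models and the joint law}\label{sec:models}

Let $D$ be a splitting. By induction on $k$, the map $C_jD$ is an isomorphism from $P_j(W_1\oplus\dots\oplus W_k)$ onto $C_jV_k$. We use $D$ to identify $H$ with $W$, and $C_jD$ to identify $H_j$ with $P_jW$. Then
\begin{equation}\label{eq:coord}
C_j=P_j+E_jQ_j,\qquad g_j^z=\tau_{E_jz}\nu_j,
\end{equation}
where the linear map $E_j:Q_jW\to P_jW$ \emph{lowers the level}: it sends $Q_jW_k$ into $W_1\oplus\dots\oplus W_{k-1}$.

Two such identifications differ by unipotent maps, so they define the same Lebesgue measures on $H$ and $H_j$. We use these measures from now on. This changes neither $\delta$ nor $d$, and it gives $\BL=1$ by (b) and (c). Checking block by block, we see that every model law satisfies
\begin{equation}\label{eq:nuprod}
\nu(x)=\prod_j\nu_j(P_jx)^{p_j}.
\end{equation}

Recall that $d^2$ is jointly convex, decreases under push-forward, and is at most the relative entropy. Also,
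\begin{equation}\label{eq:change}
\int G\,d\mu'\le2\int G\,d\mu+2d(\mu,\mu')^2\qquad\text{whenever }0\le G\le1.
\end{equation}

We need one pointwise inequality. For fixed weights $q_j>0$, any $a_j\ge0$ and $G=\prod_ja_j^{q_j}$,
\begin{equation}\label{eq:point}
\sum_jq_j(1-a_j)-C(1-G)^2\le1-G\le\sum_jq_j(1-a_j)+C\sum_j(1-a_j)^2.
\end{equation}
Indeed, $1-a\le-\log a$ for all $a>0$, and $-\log a\le1-a+2(1-a)^2$ for $a\ge\frac12$. This gives the left inequality if $G\ge\frac12$, and the right one if all $a_j\ge\frac12$. The other cases are trivial for large $C$.

\begin{lemma}\label{lem:compare}
For every model and every tuple $f$ of probability densities,
\[
\delta(f)+d(F,\nu)^2\sim\sum_j\int d(f_j,g_j^z)^2\,d\rho_j(z).
\]
\end{lemma}

\begin{proof}
Let $e_j$ be the $j$-th term on the right. On $\{\nu>0\}$ put $a_j(x)=(f_j(C_jx)/\nu_j(P_jx))^{1/2}$. By \eqref{eq:coord}, we have $\E_\nu(1-a_j)=e_j/2$ and $\E_\nu(1-a_j)^2\le e_j$. By \eqref{eq:nuprod}, the function $G=\prod a_j^{p_j}$ equals $\sqrt{F/\nu}$. Therefore
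\[
2\E_\nu(1-G)=\delta(f)+d(F,\nu)^2,\qquad \E_\nu(1-G)^2\le d(F,\nu)^2.
\]
It remains to integrate \eqref{eq:point}.
\end{proof}

Call a random vector \emph{regular} if it is bounded and has finite differential entropy $h$. Its images under linear surjections are regular, and so are almost all its conditional laws on the fibres. For a regular $X$ in $H$, set
\[
\Delta(X)=\sum_jp_jh(C_jX)-h(X).
\]
If $\mu$ is the density of $X$ and $f_j$ is that of $C_jX$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\delta(f)+d(F,\mu)^2=2-2\int\sqrt{F\mu}\le-2\log\int\sqrt{F\mu}\le\int\mu\log\frac\mu F=\Delta(X).
\end{equation}
In particular $\Delta\ge0$, which is the entropic form of the Brascamp-Lieb inequality \cite{CC}. Theorem~\ref{thm:main} will follow from the next statement.

\begin{proposition}\label{prop:main}
If $X$ is regular and $\eps>\Delta(X)$, there is a model $(D,\nu)$ with $d(\Law(D^{-1}X),\nu)^2\lesssim\eps$.
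\end{proposition}

\begin{lemma}\label{lem:simple}
Proposition~\ref{prop:main} holds for simple data.
\end{lemma}

\begin{proof}
In dimension one, every density is a model law. Otherwise, apply Theorem~\ref{thm:Amm} to the marginals $f$ of $X$. The resulting extremizer consists of the marginals of a model law $\nu$, and $E_j=0$. Lemma~\ref{lem:compare} gives $d(F,\nu)^2\lesssim\delta(f)$, and we conclude by \eqref{eq:jensen}.
\end{proof}

For $v\in W$, let $|v|_\nu=d(\nu,\tau_v\nu)$. This quantity is even and subadditive, and it does not increase when $v$ is projected onto a block.

\begin{lemma}\label{lem:align}
Suppose that $\Delta(X)\le\eps$ and $d(\Law(D^{-1}X),\nu)^2\lesssim\eps$. Then $\E|E_j(z-z')|_\nu^2\lesssim\eps$ for every coupling $(z,z')$ of $\rho_j$ with itself.
\end{lemma}

\begin{proof}
Let $f$ be the tuple of marginals of $X$. By \eqref{eq:jensen} and Lemma~\ref{lem:compare}, $\E\,d(f_j,g_j^z)^2\lesssim\eps$, and likewise for $z'$. Finally, $|E_j(z-z')|_\nu=d(g_j^z,g_j^{z'})$.
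\end{proof}

\section{Two substitutes for the spectral gap}\label{sec:gap}

The first lemma concerns functions that are nearly determined by each of too many projections. It holds for any finite datum.

\begin{lemma}\label{lem:const}
Let $Y$ be regular with $\Delta(Y)\le\eps$, and let $J\subset\{1,\dots,m\}$ satisfy $\sum_{j\in J}p_j>1$. Let $\psi$ and $\psi_j$ be real measurable functions with $\E(|\psi(Y)-\psi_j(C_jY)|^2\wedge1)\le\eps$ for $j\in J$. Then $\E(|\psi(Y)-c|^2\wedge1)\lesssim\eps$ for some $c\in\R$.
\end{lemma}

\begin{proof}
Subtract a median of $\psi(Y)$ from all the functions, and truncate them to $[-1,1]$. Then $\E\Var(\psi\,|\,C_jY)\le4\eps$ for $j\in J$. Since the median is zero, it suffices to show that $\Var\,\psi\lesssim\eps$.

Let $\mu$ be the density of $Y$, let $\chi=(\psi-\E\psi)/2$, and let $0<\theta<1$. The function
\[
\omega(u)=\tfrac12(1+u)\log(1+u)+\tfrac12(1-u)\log(1-u)
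\]
satisfies $u^2\le2\omega(u)\le u^2+u^4$ on $[-1,1]$. Averaging the inequality $\Delta\ge0$ over the two densities $(1\pm\theta\chi)\mu$ gives
\[
\sum_jp_j\,\E\,\omega\big(\theta\E[\chi\,|\,C_jY]\big)\le\E\,\omega(\theta\chi)+\eps.
\]
Hence $\sum_{j\in J}p_j(\Var\,\chi-\eps)\le(1+\theta^2)\Var\,\chi+2\eps/\theta^2$. Choose $\theta$ with $1+\theta^2<\sum_{j\in J}p_j$.
\end{proof}

Let $w$ be a standard Gaussian vector and $R$ an orthogonal projection. On the Hermite polynomials of degree $k$, viewed as symmetric $k$-tensors, the operator $\E[\,\cdot\,|\,Rw]$ acts as $R^{\otimes k}$; see \cite[Section 3]{Amm}. Suppose that the kernels of the projections $R_j$ span the space. Then $\sum_j(\id-R_j)\ge c\,\id$, and $R_j^{\otimes k}\le R_j\otimes\id$ for $k\ge1$. Every Hilbert-valued $\varphi\in L^2$ therefore satisfies
\begin{equation}\label{eq:gibbs}
\E\|\varphi-\E\varphi\|^2\le c^{-1}\sum_j\E\big\|\varphi-\E[\varphi\,|\,R_jw]\big\|^2.
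\end{equation}

For the rest of this section, $V$ and $U$ are two Gaussian levels, both with projections denoted by $P_j$. Since no line of $V$ is critical,
\begin{equation}\label{eq:inj}
\text{if }\ \sum_{j\in S}p_j\le1,\ \text{ the maps }P_j,\ j\notin S,\ \text{ have no common kernel in }V.
\end{equation}
In particular, the set $J=\{j:P_jV\ne0\}$ satisfies $\sum_{j\in J}p_j>1$.

The second lemma is a linearity test. Steps 1 and 2 of its proof adapt the degree-three spectral gap and the treatment of large values in \cite{Amm}.

\begin{lemma}\label{lem:linear}
Let $w,w'$ be independent standard Gaussian vectors in $U$, and set $w^j=P_jw+Q_jw'$. Let $b:U\to V$ be measurable, let $s_j:Q_jU\to P_jV$ be linear, and put
\[
e=\sum_j\E\Big(\big|P_j(b(w^j)-b(w))+s_j(w^j-w)\big|^2\wedge1\Big),\qquad
\eta(b)=\inf_{a\text{ affine}}\E\big(|b(w)-a(w)|^2\wedge1\big).
\]
Then $\eta(b)\lesssim e$, uniformly in the maps $s_j$.
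\end{lemma}

\begin{proof}
\textbf{Step 1 (Without truncation):} We claim that $\sum_jp_jP_j^{\otimes3}$ has norm less than $1$ on $V\otimes U\otimes U$. Let $P_j^{(a)}$ denote $P_j$ acting on the $a$-th factor. We have $P_j^{\otimes3}\le P_j^{(a)}$ and $\sum_jp_jP_j^{(a)}=\id$. So if the claim fails, there is $\xi\ne0$ with $P_j^{(1)}\xi=P_j^{(2)}\xi=P_j^{(3)}\xi$ for all $j$.

The range of $\xi$, seen as a map $U\otimes U\to V$, is invariant under all the $P_j$, so it equals $V$. Moreover,
\[
P_i^{(1)}P_j^{(1)}\xi=P_j^{(2)}P_i^{(3)}\xi=P_j^{(1)}P_i^{(1)}\xi.
\]
Thus the $P_j$ commute on $V$. A common eigenvector spans a critical line, which is impossible. This proves the claim.

On $V$-valued Hermite polynomials of degree $k\ge2$, the operator $b\mapsto\sum_jp_j\E[P_jb\,|\,P_jw]$ acts as $\sum_jp_jP_j\otimes P_j^{\otimes k}$. This is at most $(\sum_jp_jP_j^{\otimes3})\otimes\id$. The terms $s_j(w^j-w)$ have degree one, so for $b\in L^2$ we obtain
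\begin{equation}\label{eq:L2}
\inf_{a\text{ affine}}\E|b-a|^2\lesssim\sum_j\E\big|P_j(b(w^j)-b(w))+s_j(w^j-w)\big|^2.
\end{equation}

\smallskip\noindent\textbf{Step 2 (The local estimate):} Suppose that $\eta:=\E(|b|^2\wedge1)$ is small and that $e\le\eta$. The triangle inequality gives $\|s_j\|^2\lesssim\eta$. Fixing a suitable value of $w'$ for each $j$, we find functions $b_j$ with
\[
\E\big(|P_jb(w)+s_jQ_jw-b_j(P_jw)|^2\wedge1\big)\le e,\qquad\text{and hence}\qquad\PP(|b_j(P_jw)|>1)\lesssim\eta.
\]
Outside an event of probability $O(e+\eta^2)$, we have $|P_jb(w)-b_j(P_jw)|\le2$ for all $j$.

By \eqref{eq:inj}, there is a constant $R$ such that every $v\in V$ with $|v|>R$ satisfies $\sum_{j:|P_jv|>3}p_j>1$. Choose $\alpha\in(0,1]$ such that every sum of exponents exceeding $1$ is at least $1+\alpha$. If $\sum_{j\in S}p_j>1$, the Brascamp-Lieb inequality on $U$ gives
\[
\PP\big(|b_j(P_jw)|>1\text{ for all }j\in S\big)\le\prod_{j\in S}\PP(|b_j(P_jw)|>1)^{p_j}\lesssim\eta^{1+\alpha}.
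\]
It follows that $\PP(|b|>R)\lesssim e+\eta^{1+\alpha}$.

Now apply \eqref{eq:L2} to $b1_{\{|b|\le R\}}$. The event $|s_j(w^j-w)|>1$ contributes $O(\eta^2)$ to the right side, by a fourth moment bound. Off this event the integrand is bounded, and it is the integrand for $b$ except with probability $O(e+\eta^{1+\alpha})$. Therefore $\eta(b)\lesssim e+\eta^{1+\alpha}$.

Subtracting an affine map from $b$ and adjusting the $s_j$ leaves $e$ unchanged. So if $\eta(b)>0$, we may arrange that $\eta\le2\eta(b)$. The case $e>\eta$ is trivial. We have thus found constants $\eta_0,C_0>0$ such that $\eta(b)\le\eta_0$ implies $\eta(b)\le C_0e$.

\smallskip\noindent\textbf{Step 3 (Local to global):} For $0<\lambda\le1$, replacing $(b,s_j)$ by $(\lambda b,\lambda s_j)$ does not increase $e$. For $\lambda'\le\lambda$ we have $\eta(\lambda'b)\le\eta(\lambda b)\le(\lambda/\lambda')^2\eta(\lambda'b)$, so $\eta(\lambda b)$ is continuous in $\lambda$. It tends to $0$ with $\lambda$. If $\eta(b)>\eta_0$, there is therefore a $\lambda$ with $\eta(\lambda b)=\eta_0$. Step 2 gives $\eta_0\le C_0e$, whence $\eta(b)\le1\lesssim e$.
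\end{proof}

\begin{lemma}\label{lem:schur}
For every $i\in J$ and every linear map $\Lambda:U\to V$, we have $\|\Lambda\|\lesssim\|P_i\Lambda\|+\sum_j\|P_j\Lambda Q_j\|$.
\end{lemma}

\begin{proof}
It suffices to show that $\Lambda=0$ if the right side vanishes. In Hilbert-Schmidt norm,
\[
\|\Lambda\|^2=\sum_jp_j\|P_j\Lambda\|^2=\sum_jp_j\|P_j\Lambda P_j\|^2\le\sum_jp_j\|\Lambda P_j\|^2=\|\Lambda\|^2.
\]
So $\Lambda P_j=P_j\Lambda P_j=P_j\Lambda$, and the range of $\Lambda$ is $0$ or $V$. It is not $V$, because $P_i\Lambda=0$ and $i\in J$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For random elements of a metric space, we write $\xi\approx\xi'$ if $\E(\operatorname{dist}(\xi,\xi')^2\wedge1)\lesssim\eps$. On densities the metric is $d$. Since $\eps>0$, all nearly optimal parameters below can be taken from a countable dense set, and so chosen measurably.

\begin{proof}[Proof of Proposition~\ref{prop:main}]
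We use induction on $r$. The case $r=1$ is Lemma~\ref{lem:simple}.

\smallskip\noindent\textbf{Step 1 (The chain rule):} Let $V=V_1=W_1$, $W'=W_2\oplus\dots\oplus W_r$ and $Y=X\bmod V$. In the coordinates of any splitting, $X=S+Y$ with $S\in V$ and $Y\in W'$, and
\[
C_jX=(P_jS+t_jY)+C_j'Y.
\]
Here $t_j:W'\to P_jV$ is linear, and the $C_j'$ are the maps of the quotient datum. Let $\kappa_y$ be the law of $S$ given $Y=y$, extended to a Borel function on all of $W'$. The chain rule for entropy gives
\[
\Delta(X)=\Delta(Y)+\E\Delta(\kappa_Y)+\sum_jp_j\,I(P_jS+t_jY;\,Y\,|\,C_j'Y),
\]
where $I$ is mutual information, and the deficits on the right refer to the data on $H/V$ and $V$. All terms are non-negative, so each is at most $\eps$.

By induction, we may choose the splitting so that $d(\Law(Y),\nu)^2\lesssim\eps$ for a model law $\nu$ on $W'$. In the rest of the proof, $\nu_j$, $\rho_j$ and $E_j$ refer to this model of the quotient. Thus $C_j'=P_j+E_jQ_j$, and Lemma~\ref{lem:align} applies. We remain free to replace $S$ by $S-LY$ for any linear map $L$, since this is a change of splitting.

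By \eqref{eq:change}, a relation $\approx$ between functions on $W'$ has the same meaning under $\Law(Y)$, under $\nu$, and under any law within $O(\sqrt\eps)$ of them. Call a function $\Phi$ on $W'$ \emph{$j$-invariant} if $\Phi(y)\approx\Psi(C_j'y)$ for some measurable $\Psi$. The bound on the mutual information shows that
\begin{equation}\label{eq:Phi}
\Phi_j(y):=\Law(P_jS+t_jy\,|\,Y=y)\quad\text{is $j$-invariant.}
\end{equation}

\smallskip\noindent\textbf{Step 2 (Resampling):} Let $(z,z')$ be a coupling of $\rho_j$ with itself, and let $u$ be independent of it, with law $\nu_j$. We call
\[
y=u+z,\qquad y'=y+(\id-E_j)(z'-z)
\]
a \emph{$j$-pair}. Then $y$ has law $\nu$, and $C_j'y'=C_j'y$. Convexity and Lemma~\ref{lem:align} give
\[
d(\Law(y'),\nu)^2\le\E|E_j(z'-z)|_\nu^2\lesssim\eps.
\]
Hence every $j$-invariant $\Phi$ satisfies $\Phi(y)\approx\Phi(y')$.

The pair is \emph{full} if $z$ and $z'$ are independent. Conversely, if $\Phi(y)\approx\Phi(y')$ for the full $j$-pair, then $\Phi$ is $j$-invariant. Indeed, $y'=C_j'y+(\id-E_j)z'$, and we may fix a good value of $z'$.

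\smallskip\noindent\textbf{Step 3 ($V$ is a line of type $A$):} We shall change coordinates so that $\kappa_y$ depends, up to a small error, only on the component of $y$ in $W_A':=W_A\cap W'$.

\smallskip\noindent\textit{Step 3.1 (Choice of directions).} Every block $\sB\ne W_A'$ of $W'$ has a decomposition
\[
\sB=\bigoplus_{j\in A}\sB_j,\qquad\sB_j\subset\ker P_j,
\]
depending only on the graded datum. If $\sB$ has type $B\ne A$, pick $j\in A\setminus B$ and take $\sB_j=\sB$, the other summands being zero. Such a $j$ exists because $A$ and $B$ both have total weight $1$. If $\sB$ is Gaussian, the spaces $\sB\cap\ker P_j$, $j\in A$, span it. Otherwise some $v\ne0$ in $\sB$ would be fixed by all $P_j$ with $j\in A$. It would then be killed by the other $P_j$, contrary to \eqref{eq:inj}.

Define $\Theta:W'\to W'$ by $\Theta=0$ on $W_A'$ and $\Theta=E_j$ on each $\sB_j$. This map lowers the level, so $T=\id-\Theta$ is unipotent. Moreover, $C_j'T$ vanishes on each $\sB_j$.

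\smallskip\noindent\textit{Step 3.2 (The law of $T^{-1}Y$ is close to a model law).} Let $x,x'$ be independent with law $\nu$. We claim that
\begin{equation}\label{eq:Theta}
\E|\Theta(x-x')|_\nu^2\lesssim\eps.
\end{equation}
By subadditivity, it suffices to bound $\E|E_jv|_\nu^2$, where $v$ is the component of $x-x'$ in one space $\sB_j$.

If $\sB$ is a sum of lines, then $v=z-z'$ for a coupling of $\rho_j$ with itself, and Lemma~\ref{lem:align} applies. If $\sB=W_k$ is Gaussian, then $v$ is a centered Gaussian vector in $Q_jW_k$ with covariance $O(\sigma_k^2)$. For a fixed integer $M$, the vector $v/M$ has covariance at most $4\sigma_k^2\id$. It is then again of the form $z-z'$: take $z,z'=\zeta\pm v/2M$ for a suitable independent $\zeta$. Since $|E_jv|_\nu\le M|E_jv/M|_\nu$, this proves \eqref{eq:Theta}.

Fix $x_0$ such that $\vartheta(x)=\Theta(x-x_0)$ satisfies $\E|\vartheta(x)|_\nu^2\lesssim\eps$. For every block $\sB$, including $W_A'$, the component $\vartheta_\sB(x)$ does not depend on $x_\sB$. For Gaussian blocks, this is because $\Theta$ lowers the level. For a block of type $B\ne A$, it is because $\Theta\sB\subset P_jW'$ with $j\notin B$. For $W_A'$, it is because $\Theta W_A'=0$.

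Let $\nu_\sB$ be the factor of $\nu$ on $\sB$, and set $a_\sB=(\nu_\sB(x_\sB-\vartheta_\sB(x))/\nu_\sB(x_\sB))^{1/2}$. Integrating first in $x_\sB$ gives $\E(1-a_\sB)\lesssim\eps$ and $\E(1-a_\sB)^2\lesssim\eps$. By \eqref{eq:point} with unit weights,
\[
\int\sqrt{\nu(x)\,\nu(x-\vartheta(x))}\,dx=\E\prod_\sB a_\sB\ge1-O(\eps).
\]
The map $x\mapsto x-\vartheta(x)=Tx+\Theta x_0$ preserves volume, so it moves $\nu$ by $O(\sqrt\eps)$. Hence $\tilde Y=T^{-1}Y$ has a law within $O(\sqrt\eps)$ of a translate $\tilde\nu$ of $\nu$, which is again a model law.

\smallskip\noindent\textit{Step 3.3 (Conclusion).} Define $L:W'\to V$ by $L=0$ on $W_A'$ and $L=-t_jT$ on each $\sB_j$. The coordinates $\tilde S=S-L\tilde Y$ and $\tilde Y$ come from a splitting of $H$. Let $\tilde\kappa_y$ be the law of $\tilde S$ given $\tilde Y=y$. For $j\in A$ we have $P_jS=S$, so \eqref{eq:Phi} gives, under $\tilde\nu$,
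\[
\tilde\kappa_y=\tau_{-(L+t_jT)y}\Phi_j(Ty)\approx\tau_{-(L+t_jT)y}\Psi_j(C_j'Ty).
\]
The right side is exactly invariant under translation of $y$ by each $\sB_j$.

Consider the unit vectors $\varphi(y)=\sqrt{\tilde\kappa_y}\in L^2(V)$. The expected variance of $\varphi$ in any block $\sB\ne W_A'$ is $O(\eps)$. This is immediate for a sum of lines, and it follows from \eqref{eq:gibbs} for a Gaussian block. By the Efron-Stein inequality, the expected variance in all these blocks together is $O(\eps)$. Freezing them at a good value, we get $\tilde\kappa_y\approx\kappa'_{y_A}$, where $y_A$ is the component of $y$ in $W_A'$.

The measure $\tilde\nu(dy)\,\kappa'_{y_A}(ds)$ is a model law on $W$, and it is within $O(\sqrt\eps)$ of $\Law(\tilde S+\tilde Y)$.

\smallskip\noindent\textbf{Step 4 ($V$ is Gaussian):} Lemma~\ref{lem:simple} gives $\kappa_y\approx\cN(b(y),\sigma(y)^2\id)$ for measurable functions $b$ and $\sigma$. It suffices to prove that $\sigma$ is nearly constant and $b$ is nearly affine.

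\smallskip\noindent\textit{Step 4.1 (The variance).} Let $J=\{j:P_jV\neq0\}$. For $j\in J$, we have $\Phi_j(y)\approx\cN(P_jb(y)+t_jy,\sigma(y)^2\id)$ on $P_jV$. Two Gaussians with covariances $\sigma^2\id$ and $\sigma'^2\id$ satisfy $d^2\gtrsim|\log(\sigma/\sigma')|^2\wedge1$, and the two sides are comparable if the means agree.

By \eqref{eq:Phi} and Step 2, $\log\sigma$ is therefore $j$-invariant for all $j\in J$. Lemma~\ref{lem:const} allows us to take $\sigma$ constant, and we may dilate $X$ so that $\sigma=1$. Since $d(\cN(a,\id),\cN(a',\id))^2\sim|a-a'|^2\wedge1$, the same argument shows that
\begin{equation}\label{eq:Fj}
G_j(y):=P_jb(y)+t_jy\quad\text{is $j$-invariant for every }j.
\end{equation}

Write $y_{>l}$ for the part of $y$ of level greater than $l$. We prove by induction on $l=1,\dots,r$ that
\begin{equation}\label{eq:desc}
b(y)\approx L_ly+b_l(y_{>l})\qquad\text{with $L_l$ linear.}
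\end{equation}
The case $l=1$ is trivial. In the case $l=r$, the function $b_r$ is a constant. Then $S-L_rY$ and $Y$ have a joint law within $O(\sqrt\eps)$ of the model law $\cN(b_r,\id)\otimes\nu$, which completes the proof.

Assume \eqref{eq:desc} for $l-1$. Replacing $b$ by $b_{l-1}$ and $t_j$ by $t_j+P_jL_{l-1}$ preserves \eqref{eq:Fj}. So we may assume that $b$ depends only on the levels $\ge l$.

Consider a $j$-pair in which $v=z'-z$ involves only levels $\le l$. Then $E_jv$ involves only levels $<l$, so $b(y')=b(y+v)$. Thus \eqref{eq:Fj} yields
\begin{equation}\label{eq:move}
P_j\big(b(y+v)-b(y)\big)+t_j(\id-E_j)v\approx0.
\end{equation}

\smallskip\noindent\textit{Step 4.2 ($W_l$ is a line of type $B$).} Let $\Pi$ be the orthogonal projection onto the sum of the lines of type $B$ and level $\le l$. Let $y+v$ be obtained from $y$ by resampling $\Pi y$ from its conditional law given the other coordinates. This conditional law depends only on $y_{>l}$.

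The same $v$ defines a $j$-pair for every $j\notin B$. By \eqref{eq:inj}, there are fixed linear maps $R_j$ with $\sum_{j\notin B}R_jP_j=\id$ on $V$. Put $L=-\sum_{j\notin B}R_jt_j(\id-E_j)\Pi$. Then \eqref{eq:move} gives
\[
(b-L)(y+v)\approx(b-L)(y).
\]
The function $b-L$ depends only on $\Pi y$ and $y_{>l}$. So the left side is a function of $y_{>l}$ and of the independent randomness used in the resampling. Fixing a good value of the latter proves \eqref{eq:desc}.

\smallskip\noindent\textit{Step 4.3 ($W_l$ is Gaussian).} Let $w=w(y)$ be the component of $y$ in $U=W_l$, centered and divided by $\sigma_l$. Under $\nu$, it is a standard Gaussian vector independent of $y_{>l}$. Take $v=\sigma_l(w^j-w)$ in \eqref{eq:move}, and apply Lemma~\ref{lem:linear} for each value of $y_{>l}$, with $s_j=\sigma_lt_j(\id-E_j)$. We obtain
\begin{equation}\label{eq:Lambda}
b(y)\approx\Lambda(y)w+\beta(y),
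\end{equation}
where the linear map $\Lambda(y):U\to V$ and the vector $\beta(y)$ depend only on $y_{>l}$. It remains to show that $\Lambda$ is nearly constant. Inserting \eqref{eq:Lambda} in \eqref{eq:move} gives
\begin{equation}\label{eq:Lambda2}
P_j\Lambda(y)Q_j\approx-s_jQ_j\qquad\text{for all }j.
\end{equation}

Fix $i\in J$, and let $(y,y')$ be the full $i$-pair. Let $\xi$ be an independent vector, uniform in the unit ball of $U$, and let $\Omega=\{|w(y)|\le2,\ |w(y')|\le2\}$.

On $\{|w(y)|\le2\}$, translation by $\sigma_l\xi$ changes the density $\nu$ by a bounded factor. So, on $\Omega$, the relations \eqref{eq:Fj} and \eqref{eq:Lambda} hold at $y+\sigma_l\xi$ as well as at $y$. By \eqref{eq:change}, they also hold at $y'+\sigma_l\xi$ and $y'$. Because $C_i'y=C_i'y'$, we have on $\Omega$
\[
P_i\Lambda(y)\xi+\sigma_lt_i\xi\approx G_i(y+\sigma_l\xi)-G_i(y)\approx G_i(y'+\sigma_l\xi)-G_i(y')\approx P_i\Lambda(y')\xi+\sigma_lt_i\xi.
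\]
Averaging over $\xi$ gives
\[
\E\big[(\|P_i(\Lambda(y)-\Lambda(y'))\|^2\wedge1)1_\Omega\big]\lesssim\eps.
\]

To remove $\Omega$, condition on the components of $u,z,z'$ of level greater than $l$. These determine $\Lambda(y)$, $\Lambda(y')$, and the component $\sigma_l\zeta$ of $E_i(z'-z)$ in $U$. Conditionally, $w(y)$ and $w(y')+\zeta$ are standard Gaussian vectors with a fixed joint law. So $\Omega$ has conditional probability at least $c>0$ whenever $|\zeta|\le1$. By Lemma~\ref{lem:align}, $\PP(|\zeta|>1)\lesssim\eps$. Therefore $P_i\Lambda(y)\approx P_i\Lambda(y')$.

Together with \eqref{eq:Lambda2} and Lemma~\ref{lem:schur}, this gives $\Lambda(y)\approx\Lambda(y')$. So $\Lambda$ is $i$-invariant for every $i\in J$. Applying Lemma~\ref{lem:const} to its entries, we find a constant map $\Lambda_0$ with $\Lambda\approx\Lambda_0$. Then $b(y)\approx\Lambda_0w+\beta(y)$, which is of the form \eqref{eq:desc}.
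\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The left inequality is contained in Lemma~\ref{lem:compare}. Both sides of the right inequality are continuous in $f\in\prod_jL^1$. We may therefore assume that the $f_j$ are bounded with compact support, and also that $\delta(f)\le\frac12$.

Let $X$ have density $\mu=F/\int F$. It is regular, because $\bigcap_j\ker C_j=0$. Gibbs' inequality gives
\[
h(X)=\log\int F-\sum_jp_j\E\log f_j(C_jX)\ge\log\int F+\sum_jp_jh(C_jX).
\]
Hence $\Delta(X)\le-\log(1-\delta(f))\le2\delta(f)$. We also have $d(F,\mu)^2\le\delta(f)$. For any $\eps>2\delta(f)$, Proposition~\ref{prop:main} now provides a model with $d(F,\nu)^2\lesssim\eps$. Lemma~\ref{lem:compare} concludes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:inverse}}\label{sec:inverse}

In this section the datum is simple and $n\ge2$. We put it in geometric form and discard the indices with $n_j=0$. Recall from \eqref{eq:inj} that $\sum_jp_j>1$. Constants depend on the datum and on the finitely many subspaces that occur.

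Let $N_j=\ker C_j$. Let $\cL$ be the lattice of subspaces generated by $0$, $H$ and the $N_j$ under sums and intersections. Its relevance to Brascamp-Lieb data was shown in \cite{Val2}.

Simplicity gives room to perturb the datum. Let $U$ be a subspace of codimension $k$. For small $t>0$, the maps $C_1,\dots,C_m$ and $H\to H/U$, with exponents
\begin{equation}\label{eq:perturb}
(1-tk/n)p_1,\ \dots,\ (1-tk/n)p_m,\ t,
\end{equation}
satisfy the conditions in (a). They therefore form a finite datum.

\subsection{The kernel lattice}
A \emph{diamond} is a family $U_0\subsetneq U_1,U_2,U_3\subsetneq U_4$ in $\cL$ such that $U_1,U_2,U_3$ have pairwise intersections $U_0$ and pairwise sums $U_4$. One can then identify $U_4/U_0$ with $Z\oplus Z$, for some space $Z$, so that the three middle spaces are $\{a=0\}$, $\{b=0\}$ and $\{a+b=0\}$.

For $U,N\in\cL$, the intervals $[U\cap N,N]$ and $[U,U+N]$ are \emph{transposes} of each other. Two intervals are \emph{projective} if they are joined by a finite chain of transposes. An interval is \emph{prime} if it contains exactly two elements of $\cL$. We refer to \cite{Birk} for the theory of modular lattices.

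\begin{lemma}\label{lem:lattice}
There are a diamond and a subspace $M\ne H$ in $\cL$ such that $[U_1,U_4]$ is projective to $[M,H]$.
\end{lemma}

\begin{proof}
Suppose that $\cL$ is distributive. Then $H$ has a basis such that each $N_j$ is spanned by a subset of it \cite[Chapter 1, Proposition 7.1]{PP}. The inequalities in (a) for the $n$ coordinate lines add up to the scaling identity. So these lines are critical, which is a contradiction.

Being modular and not distributive, $\cL$ contains a diamond. Choose $U_1'\subset U_1$ in $\cL$ with $[U_0,U_1']$ prime. The spaces $U_1'$, $(U_1'+U_3)\cap U_2$ and $(U_1'+U_2)\cap U_3$ are the middle spaces of a new diamond. The six edges of a diamond are projective to each other, so we may assume that $[U_1,U_4]$ is prime.

Fix a projectivity class of prime intervals. Let $r(U,U')$ be the number of steps from this class in a maximal chain of $\cL$ from $U$ to $U'$. By the Jordan-H\"older theorem for modular lattices, $r$ is well defined, additive along chains, and equal on transposes. Furthermore, $\dim(U'/U)$ is a combination, with fixed positive coefficients, of the functions $r$ of all the classes.

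We claim that if $M_i\in\cL$ and $q_i\ge0$ satisfy
\begin{equation}\label{eq:adm}
\dim U\le\sum_iq_i\dim\big(U/(U\cap M_i)\big)\qquad\text{for all }U\in\cL,
\end{equation}
then $r(0,H)\le\sum_iq_ir(M_i,H)$. We follow the convexity argument for finiteness in \cite{BCCT}, proving the claim for all intervals of $\cL$ by induction on the dimension.

It suffices to consider a vertex $q$ of the polyhedron defined by \eqref{eq:adm} and $q\ge0$. Suppose that equality holds in \eqref{eq:adm} for some $U\ne0,H$. Then the hypothesis holds on $[0,U]$ for the spaces $M_i\cap U$, and on $[U,H]$ for the spaces $M_i+U$. We add the two conclusions, using
\[
r(M_i\cap U,U)+r(M_i+U,H)=r(M_i,H).
\]
If there is no such $U$, the vertex has exactly one non-zero coordinate $q_i$. Testing \eqref{eq:adm} on $M_i$ and on $H$ gives $M_i=0$ and $q_i\ge1$, and the claim is trivial.

The claim gives $r(0,H)\le\sum_jp_jr(N_j,H)$ for every class. These inequalities combine to the scaling identity, so each is an equality. Now choose $M$ with $[M,H]$ prime, and apply the claim to the exponents \eqref{eq:perturb} with $U=M$. We get
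\[
r(M,H)\ge\frac{\codim M}{n}\,r(0,H)>0
\]
for every class. So $[M,H]$ belongs to the class of $[U_1,U_4]$.
\end{proof}

\subsection{Additive structure}
For a regular $X$ in $H$, write $X_U=X\bmod U$ and $\ell(X)=1+\Delta(X)$.

\begin{lemma}\label{lem:flat}
For $U\in\cL$, we have $h(X_U)=\frac{\codim U}nh(X)+O(\ell(X))$. Moreover, $\Delta(X+X')\le2\Delta(X)$ if $X'$ is an independent copy of $X$.
\end{lemma}

\begin{proof}
Let $\phi(U)=h(X_U)-\frac{\codim U}nh(X)$. The entropic inequality for the datum \eqref{eq:perturb} gives $\phi(U)\ge-O(\ell)$ for every subspace $U$. Since $\sum_jp_j\phi(N_j)=\Delta(X)$, it follows that $\phi(N_j)=O(\ell)$. Next,
\begin{equation}\label{eq:submod}
0\le I(X_U;X_N\,|\,X_{U+N})=\phi(U)+\phi(N)-\phi(U\cap N)-\phi(U+N)+O(1).
\end{equation}
So the bound $\phi=O(\ell)$ passes to sums and intersections, which proves the first claim.

The second claim is the entropic form of Ball's inequality \cite[Lemma 6.1]{BCCT}. We have
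\[
2h(X)=h(X+X')+h(X|X+X'),\qquad 2h(C_jX)\ge h(C_j(X+X'))+h(C_jX|X+X'),
\]
and the conditional laws of $X$ given $X+X'$ have non-negative deficit.
\end{proof}

Suppose that, given $T$, the random vector $A$ lies in a coset of a fixed subspace. Its conditional doubling is
\[
\dbl(A|T)=h(A+A'|T)-h(A|T)\ge0,
\]
where $A'$ is a conditionally independent copy of $A$, and entropies are computed in the cosets. It is unchanged by isomorphisms of the cosets. If $I(A;B|T)$ is finite, then
\begin{equation}\label{eq:refine}
\dbl(A|T,B)\le2\,\dbl(A|T)+I(A;B|T).
\end{equation}
Indeed, independent vectors $a,a',a''$ satisfy the standard inequalities \cite{KM}
\[
h(a+a')+h(a'')\le h(a+a'+a'')+h(a'')\le h(a+a'')+h(a'+a'').
\]
Take $a,a'$ with the law of $A$ given $(T,B)$, and $a''$ with the law of $A$ given $T$. Averaging, and dropping the conditioning on $B$ on the right, gives \eqref{eq:refine}.

\begin{proposition}\label{prop:doubling}
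For every regular $X$, there is a random variable $Z$, jointly distributed with $X$, such that $I(X;Z)+\dbl(X|Z)\lesssim\ell(X)$.
\end{proposition}

\begin{proof}
Write $\ell=\ell(X)$. Call an interval $[U,U']$ of $\cL$ \emph{additive} if there is a $Z$ with
\[
I(X_U;Z\,|\,X_{U'})+\dbl(X_U\,|\,X_{U'},Z)\lesssim\ell.
\]
Only the joint law of $(X_U,Z)$ matters here. So we may always take $Z$ to be conditionally independent of $X$ given $X_U$.

\smallskip\noindent\textbf{Step 1 (The edge $[U_1,U_4]$ of a diamond is additive):} This is the entropic Balog-Szemer\'edi-Gowers argument \cite{TaoEnt,GGMT}. All entropies in this step are conditioned on $X_{U_4}$. We may then identify $X_{U_1},X_{U_2},X_{U_3}$ with vectors $a$, $b$ and $c=a+b$. By Lemma~\ref{lem:flat} and \eqref{eq:submod}, their entropies agree up to $O(\ell)$, and their pairwise mutual informations are $O(\ell)$.

Let $(a',b')$ be a conditionally independent copy of $(a,b)$ given $c$. Since $a-b'=a'-b$, submodularity gives
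\[
h(a,b,b')+h(a-b')\le h(a,b')+h(a',b)\le2h(a)+2h(b).
\]
Now $h(a,b,b')=2h(a,b)-h(c)$, so $h(a-b')\le h(c)+2I(a;b)$. As $a+a'=a-b'+c$, we obtain
\[
\dbl(a|c)\le h(c)+2I(a;b)-h(a)+I(a;c)\lesssim\ell.
\]
Thus we may take $Z=c$.

\smallskip\noindent\textbf{Step 2 (Transposes of additive intervals are additive):} Let $A=X_U$, $B=X_N$ and $T=X_{U+N}$. Then $I(A;B|T)\lesssim\ell$ by Lemma~\ref{lem:flat} and \eqref{eq:submod}. The variable $B$ determines $T$. Given $B$, the vectors $X_{U\cap N}$ and $A$ correspond under an affine isomorphism.

If $Z$ works for $[U\cap N,N]$, then $(B,Z)$ works for $[U,U+N]$, because
\[
I(A;B,Z|T)=I(A;B|T)+I(A;Z|B).
\]
Conversely, suppose that $Z$ works for $[U,U+N]$ and is conditionally independent of $X$ given $A$. Then $I(A;Z|B)\le I(A;Z|T)$ and $I(A;B|T,Z)\le I(A;B|T)$. By \eqref{eq:refine}, $\dbl(A|B,Z)\lesssim\ell$. So $Z$ works for $[U\cap N,N]$.

\smallskip\noindent\textbf{Step 3 (From $H/M$ to $H$):} By Lemma~\ref{lem:lattice} and the first two steps, $[M,H]$ is additive. We obtain $Z$ with $I(X;Z)=I(X_M;Z)\lesssim\ell$ and $\dbl(X_M|Z)\lesssim\ell$.

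Let $X^z$ have the law of $X$ given $Z=z$. It is regular for almost every $z$, and $\E\Delta(X^Z)\le\Delta(X)+I(X;Z)\lesssim\ell$. Apply Lemma~\ref{lem:flat} to $X^z$ and to the sum of two independent copies of it. This gives
\[
\dbl(X^z)=\frac n{\codim M}\,\dbl(X^z_M)+O(\ell(X^z)).
\]
It remains to average over $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
\textbf{Step 1 (Reduction to a set):} We use the interpolation argument behind the Lorentz space refinement of the inequality; see \cite{BLNS}. For $k\in\mathbb Z^m$, put
\[
S_{j,k_j}=\{2^{k_j}\le f_j<2^{k_j+1}\},\qquad a_{j,k_j}=2^{k_j}|S_{j,k_j}|,\qquad S_k=\bigcap_jC_j^{-1}S_{j,k_j},\qquad T_k=2^{p\cdot k}|S_k|.
\]
Then $\sum_{k_j}a_{j,k_j}\le1$ and $\sum_kT_k\gtrsim1/K$.

By simplicity, $|S_k|\lesssim\prod_j|S_{j,k_j}|^{q_j}$ for all $q$ near $p$ with $\sum_jq_jn_j=n$. The constant is uniform in $q$, as one sees by taking geometric means of finitely many such inequalities. Let $k^\perp$ be the component of $k$ orthogonal to $(n_j)_j$. Take $q=p+ck^\perp/|k^\perp|$ for a small $c>0$, or $q=p$ if $k^\perp=0$. For some fixed $\alpha>0$ we have $\sum_jq_j\ge1+\alpha$, and so
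\[
T_k\lesssim2^{-c|k^\perp|}\max_ja_{j,k_j}^{1+\alpha}.
\]
Since $n_j\neq0$, the sum of $2^{-c|k^\perp|/(1+\alpha)}$ over all $k$ with a given $k_j$ is bounded. Hence $\sum_kT_k^{1/(1+\alpha)}\lesssim1$, and some $k$ has $T_k\ge K^{-O(1)}$.

Set $b_j=2^{k_j}$, and choose a compact $S\subset S_k$ with at least half the measure. Then
\begin{equation}\label{eq:set}
f_j\circ C_j\ge b_j\ \text{ on }S,\qquad|C_jS|\le b_j^{-1},\qquad|S|\prod_jb_j^{p_j}\ge K^{-O(1)}.
\end{equation}

\smallskip\noindent\textbf{Step 2 (Large additive energy):} Let $X$ be uniform on $S$. By \eqref{eq:set}, $\ell(X)\lesssim\log K$. Proposition~\ref{prop:doubling} yields a conditional law of $X$, hence a random vector $\tilde X$ in $S$, with
\[
h(\tilde X)\ge\log|S|-O(\log K),\qquad\dbl(\tilde X)\lesssim\log K.
\]
Here we used that the two quantities $\log|S|-h(X^z)$ and $\dbl(X^z)$ are non-negative.

Let $\Sigma$ be the sum of two independent copies of $\tilde X$, and let $R=1_S*1_S$. Then $\E\log R(\Sigma)\ge h(\tilde X|\Sigma)=2h(\tilde X)-h(\Sigma)$. Jensen's inequality gives
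\[
\log\int R^2\ge h(\Sigma)+2\E\log R(\Sigma)\ge3h(\tilde X)-\dbl(\tilde X)\ge3\log|S|-O(\log K).
\]

\smallskip\noindent\textbf{Step 3 (The approximate group):} We use the continuous Balog-Szemer\'edi-Gowers theorem \cite[Section 5]{Tao}. It states that if a bounded open set $O$ satisfies $\int(1_O*1_O)^2\ge|O|^3/K$, with $K\ge2$, then there is a $K^{O(1)}$-approximate group $\Gamma$ with $|\Gamma|\le K^{O(1)}|O|$, some translate of which meets $O$ in measure at least $K^{-O(1)}|O|$.

Apply this to a sufficiently small open neighbourhood of $S$. We obtain $\Gamma$ and $x_0$ such that
\[
|\Gamma|\le K^{O(1)}|S|,\qquad|S'|\ge K^{-O(1)}|S|,\qquad\text{where }S'=S\cap(x_0+\Gamma).
\]
Since $|C_jS'|\le b_j^{-1}$, some coset of $N_j$ meets $S'$ in a set of measure at least $b_j|S'|$. Therefore $|(\Gamma+\Gamma)\cap N_j|\ge b_j|S'|$, and Fubini's theorem gives
\[
|C_j\Gamma|\,b_j|S'|\le|\Gamma+\Gamma+\Gamma|\le K^{O(1)}|S|.
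\]
So $b_j|C_j\Gamma|\le K^{O(1)}$ for every $j$. Together with \eqref{eq:set} and $|S|\le K^{O(1)}|\Gamma|$, this proves the first inequality in \eqref{eq:inverse}.

Finally, the Brascamp-Lieb inequality gives $|\Gamma|\le\prod_j|C_j\Gamma|^{p_j}$. Hence $\prod_j(b_j|C_j\Gamma|)^{p_j}\ge K^{-O(1)}$ by \eqref{eq:set}. As each factor is at most $K^{O(1)}$, we get $b_j\ge K^{-O(1)}/|C_j\Gamma|$ for every $j$. The set in \eqref{eq:inverse} therefore contains $S'$, which proves the second inequality.
\end{proof}

\end{document}
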